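# The conformal spectrum of the Temperley–Lieb chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Pasquier–Saleur prediction for the spectrum of the open Temperley–Lieb chain at every loop weight $\beta\in[0,2]$. On each standard module, the rescaled eigenvalues of the Hamiltonian converge, with multiplicities, to those of $L_0-c/24$ on a Virasoro Kac module. This gives the complete low-energy spectra of the dense loop model on a strip, of the open $SU(2)_k$ anyon chains and of the open spin-$\frac12$ Heisenberg chain. No string hypothesis or analyticity assumption is used.

## 1. Results

Belletête and Saint-Aubin [1] motivate their study of dilute Temperley–Lieb modules by the observation of Pasquier and Saleur [2] that Temperley–Lieb modules should become Virasoro modules in the scaling limit. We prove the spectral form of this prediction.

Let $\beta=2\cos\gamma$ with $0\le\gamma\le\pi/2$, and let $H_n=-\sum_{i=1}^{n-1}e_i\in\mathsf{TL}_n(\beta)$. Let $V_{n,d}$ be the standard module with $d$ defects, where $n\equiv d \pmod 2$. The eigenvalues of $H_n$ on $V_{n,d}$ are real [8]. List them with multiplicity as $E_0\le E_1\le\cdots$. Put
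$$\varepsilon=\frac\gamma\pi,\quad g=1-\varepsilon,\quad v=\frac{\sin\gamma}{\varepsilon},\quad c=1-\frac{6\varepsilon^2}{g},\quad h_{1,s}=\frac{(1-sg)^2-\varepsilon^2}{4g},$$
$$\Delta_d=h_{1,d+1}-\frac c{24}=\frac{(1-(d+1)g)^2}{4g}-\frac1{24}.$$
Define the levels $N_0\le N_1\le\cdots$ of the Kac module by
$$\sum_j q^{N_j}=\frac{1-q^{d+1}}{\prod_{k\ge1}(1-q^k)}.$$
We use the kernels
$$\rho(x)=\frac1{2\pi\cosh x},\quad k_\tau(x)=\frac{\varepsilon\sin2\varepsilon\tau}{\pi(\cosh2\varepsilon x-\cos2\varepsilon\tau)},\quad b(x)=\frac{-\varepsilon\sin\gamma}{\pi(\cosh2\varepsilon x+\cos\gamma)}.$$
The bulk plus boundary energy, which is affine in $n$, is
$$E^*_n=\frac v2-\pi v\int_{\mathbb R}\rho z_0,\qquad z_0=(2n+1)k_{\pi/2}+b.$$
All formulas extend to $\gamma=0$ by continuity.

**Theorem 1.** For fixed $d,j\ge0$, uniformly in $\gamma\in[0,\pi/2]$,
$$E_j=E_n^*+\frac{\pi v}{n}\Big(h_{1,d+1}-\frac c{24}+N_j+o(1)\Big)\qquad(n\to\infty).$$

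**Theorem 2.** Fix $0<u<\gamma<\pi/2$. Let $\Lambda_0,\Lambda_1,\dots$ be the eigenvalues on $V_{n,d}$ of the double-row transfer matrix $\mathbf D(u)$ of the loop model [4], in order of decreasing modulus. There are constants $f_1,f_2$, depending only on $u$ and $\gamma$, such that for fixed $d$ and $j$
$$-\log|\Lambda_j|=nf_1+f_2+\frac{2\pi}n\sin\frac{\pi u}\gamma\,\big(\Delta_d+N_j+o(1)\big).$$

**Corollary 3.** Let $g=p/p'\in(\frac12,1)$ be in lowest terms, and let $1\le s<p'$. On the irreducible quotient $I_{n,s-1}$ of $V_{n,s-1}$, the ordered eigenvalues of $n(H_n-E_n^*)/\pi v$ converge to those of $L_0-c/24$ on the irreducible Virasoro module of weight $h_{1,s}$.

For $p'=p+1$ these modules are the open RSOS, or $SU(2)_{p-1}$ anyon, chains. The case $p=4$ is the golden chain, with $c=7/10$.

**Corollary 4.** The multiplets of total spin $S=d/2$ of the Heisenberg chain $\sum_{i<n}\mathbf S_i\cdot\mathbf S_{i+1}$ have energies
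$$n\Big(\frac14-\log2\Big)+\frac{\pi-1-2\log2}4+\frac{\pi^2}{2n}\Big(S^2-\frac1{24}+N_j+o(1)\Big).$$
For even $n$, the spectral gap is asymptotic to $\pi^2/2n$.

### Previous results

These formulas were predicted in [2, 3, 4]. The full spectrum was known at free-fermion points, namely $\beta=0$ [5] and the Ising chain [6]. At $\beta=1$ it was derived in [7] from empirical rules for the zeros of transfer-matrix eigenvalues.

For the periodic XXZ chain, Kozlowski [9] proved asymptotic expansions for the ground state and for a class of particle-hole states. That approach does not exclude other low-lying states. The scaling limits in the recent preprints [10, 11] concern height functions and interfaces, and we do not use them.

To my knowledge, Theorem 1 is the first determination of all low-lying levels, with multiplicities, for these chains away from the free-fermion points. We do not treat $\beta<0$, periodic or dilute Hamiltonians, or the convergence of lattice Virasoro generators.

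### Method

We do not classify the solutions of the Bethe equations. For an eigenvalue $E$, put $\mathcal E=n(E-E_n^*)/\pi v$. The main step is a rigidity statement.

**Proposition 5.** Fix $d$. Take a sequence $n\to\infty$, parameters $\gamma_n\in(0,\pi/2)$ with $\gamma_n/\pi$ irrational, and eigenvalues of $H_n$ on $V_{n,d}$. If $\mathcal E-\Delta_d$ has a finite limit, that limit is rational.

Eigenvalues depend continuously on $\gamma$, so the proposition transports the free-fermion answer to the whole interval.

We borrow several ideas:

- the Hermitian partner chain [3, 8];
- the counting of eigenvalues by quadratic equations [15];
- the second solution of Baxter's equation [16];
- the counting function and its sum rule [17].

The new ingredients are a priori bounds valid for every low-lying state (Sections 3 and 5), and the use of two cuts and continuity in Section 7.

## 2. Algebraic input

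Until Section 7, $0<\gamma<\pi/2$. Implicit constants do not depend on $n$ or $\gamma$.

Let $R(u)$ be the six-vertex matrix with weights $\sinh(u+\eta)$, $\sinh u$, $\sinh\eta$. Let $\alpha_\pm(u)$ be linear combinations of $e^u$ and $e^{-u}$. Put
$$K^-(u)=\operatorname{diag}(\alpha_-(u),\alpha_-(-u)),\qquad K^+(u)=\operatorname{diag}(\alpha_+(u+\eta),\alpha_+(-u-\eta)),$$
$$\mathbf t(u)=\operatorname{tr}_0K_0^+(u)R_{0L}(u-\xi_L)\cdots R_{01}(u-\xi_1)K_0^-(u)R_{01}(u+\xi_1)\cdots R_{0L}(u+\xi_L).$$
Write $\mathbf T(u)=\sinh(2u)\,\mathbf t(u-\eta/2)$, $\Pi(u)=\prod_j\sinh(u-\xi_j)\sinh(u+\xi_j)$ and
$$A(u)=\sinh(2u+\eta)\,\alpha_+(u-\tfrac\eta2)\,\alpha_-(u-\tfrac\eta2)\,\Pi(u+\tfrac\eta2).$$
We use the following standard facts [2, 4, 12, 13, 14].

**(F1)** The operators $\mathbf t(u)$ commute, and $\mathbf t(u-\eta/2)$ is a polynomial in $\cosh2u$ of degree at most $L+1$. The degree is at most $L$ if $\alpha_\pm=e^{\mp u}$.

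**(F2)** $\mathbf T(u)=A(u)$ at $u=\eta/2$ and at $u=\eta/2+i\pi/2$.

**(F3)** The fusion relation is
$$\begin{aligned}&\mathbf T(u+\tfrac\eta2)\mathbf T(u-\tfrac\eta2)+A(\tfrac\eta2+u)A(\tfrac\eta2-u)\\&\qquad=-\Pi(u)\operatorname{tr}_{\mathbb C^3}\mathsf K^+\mathsf L_L(u-\xi_L)\cdots\mathsf L_1(u-\xi_1)\,\mathsf K^-\mathsf L_1(u+\xi_1)\cdots\mathsf L_L(u+\xi_L).\end{aligned}$$
Here $\mathsf K^-$ and $\mathsf K^+$ are the restrictions to $\operatorname{Sym}^2\mathbb C^2$ of $K_1^-(u-\eta)R(2u-\eta)K_2^-(u)$ and $K_2^+(u)R(-2u-\eta)K_1^+(u-\eta)$. They are diagonal in the weight basis. After rescaling that basis, $\mathsf L(u)$ is the direct sum of two scalars $\sinh(u+\eta)$ and two blocks
$$\begin{pmatrix}\sinh(u-\eta)&\varpi\\ \varpi&\sinh u\end{pmatrix},\qquad\varpi^2=\sinh\eta\sinh2\eta.$$

**(F4)** Take $\eta=i\gamma$, $L=n$, $\xi_j=0$ and $\alpha_\pm=e^{\mp u}$. Then $\mathbf t(-iu)/\sinh^{2n}\eta$ represents $\mathbf D(u)\in\mathsf{TL}_n$. The spectrum in the sector $S^z=d/2$ is the union of the spectra on $V_{n,d},V_{n,d+2},\dots$. Moreover
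$$H_n=\tfrac12\sinh\eta\,\big(\log(\mathbf T/A)\big)'(\eta/2).$$
As $u\to+\infty$, the ratio $\mathbf t(u-\eta/2)/\sinh^{2n}u$ tends to a central element, which acts on $V_{n,d}$ as $2\cos((d+1)\gamma)$.

We now rescale. Put
$$\operatorname{sh}x=\frac{\sinh\varepsilon x}\varepsilon,\quad\operatorname{ch}x=\cosh\varepsilon x,\quad\Phi=\operatorname{ch}\cdot\operatorname{sh}^{2n+1},$$
and write $f^\pm(x)=f(x\pm i\pi/2)$, $f^{\pm\pm}(x)=f(x\pm i\pi)$. Let $T(x)$ be a joint eigenvalue of $\mathbf T(\varepsilon x)/2\varepsilon^{2n+1}$ on $V_{n,d}$, and let $E$ be the corresponding energy. Then $T$ is odd and
$$E=\frac{iv}2\Big(\log\frac T{\Phi^+}\Big)'\Big(\frac{i\pi}2\Big),\qquad\lim_{x\to+\infty}\frac T\Phi=2\cos((d+1)\gamma).\tag{1}$$
Define $Y$ by $T^+T^-=\Phi^{++}\Phi^{--}(1+Y)$.

**Lemma 6.** The function $T$ is real on $\mathbb R$, and
$$|T(x)T(x+i\pi)|\le C\operatorname{ch}^2x\,\big|\operatorname{sh}(x+\tfrac{i\pi}2)\operatorname{sh}(x+\tfrac{3i\pi}2)\big|^{2n+1}\qquad(x\in\mathbb R),\tag{2}$$
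$$|Y(x)|\le C\,|\tanh\tfrac x2|^{2n}\Big|\frac{\operatorname{ch}^2}{\operatorname{ch}^{++}\operatorname{ch}^{--}}\Big|\le C\,|\tanh\tfrac x2|^{2n}\coth^2(\operatorname{Re}x)\qquad(|\operatorname{Im}x|\le\tfrac\pi2).\tag{3}$$

*Proof.* We first characterize the eigenvalues for general $\eta,\xi,\alpha_\pm$. Assume that the numbers $\pm\cosh\eta$ and $\cosh(2\xi_j\pm\eta)$ are distinct and differ from $\pm1$.

The polynomials of degree at most $L+1$ that satisfy (F2) form an affine space of dimension $L$. On it, (F3) at $u=\xi_1,\dots,\xi_L$ gives $L$ quadratic equations. A solution at infinity would be a nonzero polynomial of degree at most $L+1$ with $L+2$ zeros, so there is none. Hence there are at most $2^L$ solutions, and each persists under perturbation of the parameters.

As $\eta\to0$, the operator $\mathbf t(\xi_j)/\sinh\eta$ tends to a nonzero multiple of $K^-(\xi_j)K^+(\xi_j)$ acting on site $j$. So for generic parameters there are $2^L$ distinct joint eigenvalues, and they exhaust the solutions. By continuity, every solution is a joint eigenvalue for all parameters as above.

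Apply this to the *partner chain*, which has $L=n-1$ and $\alpha_\pm=\sinh(u+\eta)$. It has the same function $A$ as the Temperley–Lieb chain with inhomogeneities $\xi_1,\dots,\xi_{n-1},0$. By (F1)–(F3), every eigenvalue of the latter is an eigenvalue of the partner. Letting $\xi\to0$, we see that $T$ comes from the homogeneous partner chain.

For that chain $R(u)^\dagger=-R(-\bar u)$ and $K^\pm(u)^\dagger=-K^\pm(-\bar u)$. Thus $\mathbf t(u)^\dagger=\mathbf t(-\bar u)$, and $T$ is real on $\mathbb R$ by (F1).

Now let $u=\varepsilon x+\eta/2$ with $x$ real. Since
$$\sin^2\tfrac\gamma2+\sin\gamma\sin2\gamma=\sin^2\tfrac{3\gamma}2,$$
the matrix $\mathsf L(u)$ is $\varepsilon|\operatorname{sh}(x+3i\pi/2)|$ times a unitary matrix. Also $\|\mathsf K^\pm\|\le C\varepsilon^3(1+|\operatorname{sh}x|)^3\operatorname{ch}x$. By (F3), the value of $T^+T^--\Phi^{++}\Phi^{--}$ at $x+i\pi/2$ is bounded by the right side of (2). This proves (2).

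It also shows that the even function
$$\frac{(T^+T^--\Phi^{++}\Phi^{--})\coth^{2n}(x/2)}{\operatorname{ch}^2\cdot(\operatorname{sh}^{++}\operatorname{sh}^{--})^{2n+1}}$$
is bounded by $C$ on the boundary of the strip $|\operatorname{Im}x|\le\pi/2$. It is holomorphic in the strip, by (F3) with $L=n$, and bounded at infinity. The maximum principle gives the first inequality in (3). The second follows from
$$|\operatorname{ch}x|^2=\sinh^2(\varepsilon\operatorname{Re}x)+\cos^2(\varepsilon\operatorname{Im}x),$$
treating $\varepsilon\le\frac14$ and $\varepsilon\ge\frac14$ separately. ∎

**Lemma 7.** Let $\varepsilon$ be irrational. The real polynomials $Q$ in $\cosh2\varepsilon x$ that satisfy
$$TQ=\Phi^+Q^{--}+\Phi^-Q^{++}\tag{4}$$
form a two-dimensional space. Each nonzero solution has $\delta:=n+1-2\deg Q=\pm(d+1)$. For independent solutions $P,Q$, the Wronskian $P^+Q^--P^-Q^+$ is a nonzero multiple of $\Phi$.

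*Proof.* By (F2), the left side of (F3) vanishes at $u=0$. So the trace in (F3) vanishes there for generic $\xi$, hence for all $\xi$. Thus $T^+T^--\Phi^{++}\Phi^{--}=O(x^{2n+1})$.

For $\deg Q\le N$, the function $\Gamma=\Phi^+Q^{--}+\Phi^-Q^{++}-TQ$ is odd in $x$. It is a Laurent polynomial in $e^{2\varepsilon x}$ of degree at most $N+n+1$. Such functions form a space of dimension $N+n+1$. We have
$$T^-\Gamma^++\Phi^{++}\Gamma^-=(\Phi^{++}\Phi^{--}-T^+T^-)Q^++O(\Phi)=O(x^{2n+1}).$$
Since $T^-(0)=-\Phi(i\pi)\ne0$, this says that
$$\Gamma^+(x)+(1+O(x))\Gamma^+(-x)=O(x^{2n+1}).$$
The even Taylor coefficients give $n+1$ triangular linear conditions on $\Gamma$. By (F2), also $\Gamma(i\pi/2+i\pi/2\varepsilon)=0$. For large $N$ these $n+2$ conditions are independent. So $Q\mapsto\Gamma$ maps a space of dimension $N+1$ into one of dimension $N-1$, and its kernel has dimension at least two. The kernel has a real basis because $T$ is real.

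Leading coefficients in (4) give $\cos\delta\gamma=\cos((d+1)\gamma)$. So only two degrees occur, and the dimension is exactly two.

By (4), the Wronskian divided by $\Phi$ is an $i\pi$-periodic rational function of $e^{2\varepsilon x}$, hence constant. The constant is nonzero because $P/Q$ is nonconstant, and therefore not $i\pi$-periodic. ∎

## 3. Low energy forces a large zero-free region

Let $F$ be the outer function in the strip $|\operatorname{Im}x|\le\pi/2$ with $|F^\pm|=|\Phi^{++}|$ on $\mathbb R$. Thus $\log|F|$ is the Poisson integral of its boundary values. We take $F$ even and real on $\mathbb R$.

Roots of polynomials in $\cosh2\varepsilon x$ are counted in $x$ modulo $i\pi/\varepsilon$, with $|\operatorname{Im}x|\le\pi/2\varepsilon$. For a real polynomial $Q$ without roots on $\operatorname{Im}x=\pm\pi$, put
$$a=\frac{\Phi^-Q^{++}}{\Phi^+Q^{--}},\qquad z=\frac{a'}{2\pi i\,a},\qquad G=\frac{\Phi^+Q^{--}}{FQ}.$$
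Then, for $0<\operatorname{Im}x\le\pi/2$,
$$\frac{G'}G(x)=\int_{\mathbb R}\frac{z(x')\,dx'}{\sinh(x-x')}-\sum_{Q(\lambda)=0,\ |\operatorname{Im}\lambda|<\pi}\frac1{\sinh(x-\lambda)}.\tag{5}$$
Indeed, the identity $F^+F^-=\Phi^{++}\Phi^{--}$ continues $G$ to $0\le\operatorname{Im}x\le\pi$, with $GG^{++}=1/a$ on $\mathbb R$. The difference of the two sides of (5) is bounded and holomorphic in this strip. By the Plemelj formula it changes sign under $x\mapsto x+i\pi$, so it vanishes by Liouville's theorem.

The even function
$$t=\frac T{F\tanh(x/2)}$$
is a holomorphic function of $p=\cosh x$ on $\operatorname{Re}p\ge0$. By (F2) we can choose the sign of $F$ so that $t=1$ at $p=0$. Formula (1), together with (5) for $Q=1$, gives
$$\mathcal E=-\frac n{2\pi}\frac{dt}{dp}(0).$$

**Lemma 8.** Suppose that $\mathcal E$ is bounded above as $n\to\infty$. Then $\mathcal E$ is bounded, and there is $c_0>0$ such that, for large $n$,
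$$\log t(p)=-\frac{2\pi\mathcal Ep}n+O\Big(\frac{|p|^2}{n^2}\Big)\qquad(|p|\le c_0n,\ |\arg p|\le\pi/3).$$

*Proof.* Let $p_k$ be the finitely many zeros of $t$. For $\xi=\sinh x$ real, put
$$\ell(\xi)=\log|t(i\xi)|=\tfrac12\log(1+Y(x)).$$
Since $\log|t|=O(\log|p|)$ at infinity, the Poisson–Jensen formula gives
$$t(p)=\prod_k\frac{1-p/p_k}{1+p/\bar p_k}\exp\Big(\frac1\pi\int\frac{p\,\ell(\xi)\,d\xi}{p^2+\xi^2}\Big),\qquad\frac{2\pi\mathcal E}n=2\sum_k\operatorname{Re}\frac1{p_k}-\frac1\pi\int\frac{\ell\,d\xi}{\xi^2}.\tag{6}$$
By (3), $|Y|\le C(1+1/|\xi|)^{2-2n}$. Hence $\int|Y||\xi|^{-j}d\xi=O(n^{1-j})$ for $j=2,3$. As $\ell\le|Y|$, the hypothesis gives
$$\sum_k\operatorname{Re}\frac1{p_k}+\int\frac{|\ell|\,d\xi}{\xi^2}\le\frac Cn.\tag{7}$$
In particular $\mathcal E$ is bounded. Since $|\ell|\le|Y|$ when $|\xi|/n$ is small, we also get $\int|\ell||\xi|^{-3}d\xi=O(n^{-2})$.

We claim that $|p_k|/n$ is bounded below. Suppose instead that $p_k/n\to0$. By (7), $\operatorname{Re}p_k/|p_k|\to0$. Write $p_k=i\sinh x$ with $x=x_1-ix_2$ and $0\le x_2\le\pi/2$. Then $x_1\neq0$ and $\tan x_2=o(|\tanh x_1|)$. Therefore
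$$|\tanh\tfrac x2|^2=\frac{\cosh x_1-\cos x_2}{\cosh x_1+\cos x_2}\le\min\big(C\tanh^2x_1,\ e^{-1/(1+|p_k|)}\big).$$
By (3), $Y(x)\to0$. Hence $T^+(x)\neq0$, which contradicts $t(p_k)=0$.

For $|p|\le c_0n$ with $c_0$ small, the logarithm of the $k$th factor in (6) differs from its linear term by $O(|p|^2|p_k|^{-1}\operatorname{Re}p_k^{-1})$. In the stated sector, the integral differs from its linear term by $O(|p|^2\int|\ell||\xi|^{-3}d\xi)$. Summing these errors proves the lemma. ∎

## 4. Counting Bethe roots

Through Section 6 we work along a sequence as in Proposition 5. Constants may depend on $d$ and on the bound for $\mathcal E$.

Call a real solution $Q$ of (4) *generic* if its roots are simple and avoid $x$ and $x\pm i\pi$ for every real zero $x$ of $T$. The Wronskian identity shows that the solutions have no common root. So, up to scalars, all but finitely many solutions are generic. Fix one.

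The same identity shows that $Q^+$ and $Q^-$ can vanish together only at zeros of $\Phi$. This has two consequences:

- There is no root $x\pm i\pi$ with $x$ real, since (4) would force $T(x)Q(x)=0$.
- The Bethe equation $a(\lambda)=-1$ holds at each root with $\operatorname{Re}\lambda\ne0$.

A non-real root is *close* if $|\operatorname{Im}\lambda|<\pi$ and *wide* otherwise. Give it weight $\omega_\lambda=1$ or $2$ respectively. Let $M$ be the counting measure of the real roots. With $k=k_\pi$,
$$z=z_0-k*M-B,\qquad B(x)=\sum_{\lambda\text{ non-real}}k(x-\lambda).$$
Here $\int k=2g-1$ and $\int\operatorname{Re}k(x-\lambda)\,dx=2g-\omega_\lambda$. A conjugate pair at height $\pm\tau$ contributes a translate of $k_{\pi+\tau}+k_{\pi-\tau}$ to $B$. So $\|B\|_1$ is at most the number of non-real roots.

For a function or measure $f$, write $\widetilde f(x)=\int_{(x,\infty)}f$. Put $\sigma=\delta\varepsilon$ and $W=\sigma+\widetilde z$. On the real axis,
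$$a=e^{-2\pi iW},\qquad1+a=\frac{TQ}{\Phi^+Q^{--}}.$$
Thus $W\in\frac12+\mathbb Z$ exactly at the real zeros of $TQ$.

Let $s\in[-\frac12,\frac12]$ be $W$ minus its nearest integer, taken right-continuous, and let $s_\infty=s(+\infty)$. Define a signed measure $\nu$ by
$$\widetilde\nu=W-s-(\sigma-s_\infty)-\widetilde M,\qquad\text{so that}\quad\nu=z+s'-M.$$
The measure $\nu$ is even. It has mass $0$ or $-2$ at each real root, mass $0$ or $\pm1$ at each real zero of $T$, and no other mass.

Let $N_r,N_c,N_w$ count the real, close and wide roots. Then $N_r+N_c+N_w=n+1-\delta$ and $\int z=2n+1-2\sigma-N_r-N_c$. Since $z$ is even,
$$\delta g+s_\infty-\widetilde\nu(0)+\tfrac12\sum_\lambda\omega_\lambda=s(0)+\tfrac12\le1.\tag{8}$$
Let $\mathfrak h$ be one plus the number of positive zeros of $T$. By (8), both $\|\nu\|$ and the number of non-real roots are $O(\mathfrak h)$.

For $y>0$ define the integer
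$$r(y)=\delta g+s_\infty-\widetilde\nu(y)+\sum_{\operatorname{Re}\lambda>y}\omega_\lambda.$$
If $T$ has no zeros in $(0,y_1]$, then $\nu\le0$ there. Hence, for $0<y_2<y_1$,
$$r(y_1)+\sum_{y_2<\operatorname{Re}\lambda\le y_1}\omega_\lambda\le r(y_2)\le1.\tag{9}$$

Next we subtract the vacuum counting function. Put
$$Z=(2n+1)\widetilde\rho=\frac{2n+1}\pi\arctan e^{-x},\qquad w=W-Z,\qquad m=\widetilde M-Z.$$
The Fourier transforms of $\rho$ and $k_\tau$ are
$$\frac1{2\cosh(\pi\omega/2)}\qquad\text{and}\qquad\frac{\sinh(\omega(\pi/2\varepsilon-\tau))}{\sinh(\omega\pi/2\varepsilon)}.$$
They give $\rho+k*\rho=k_{\pi/2}$, and therefore
$$m=w-(s+\widetilde\nu+\sigma-s_\infty),\qquad w=\sigma-k*m-\widetilde B+\widetilde b.\tag{10}$$
They also give $(1+k*)^{-1}=1-\psi*$, where $\psi=\rho*k^\sharp$ and $k^\sharp$ is $k_{\pi/2}$ with $\varepsilon$ replaced by $\varepsilon/g$. Uniformly in $\varepsilon$,
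$$|k|+|\psi|\le C(1+|x|)^{-2},\qquad|\psi^{(j)}|\le C(1+|x|)^{-3}\quad(j=1,2,3).\tag{11}$$
Solving (10) for $m$ gives $\|m\|_\infty=O(\mathfrak h)$.

## 5. The number of real zeros is bounded

**Lemma 9.** $\mathfrak h=O(1)$.

*Proof.* Define $x_0>0$ by $\cosh x_0=c_0n$. By Lemma 8, $T$ has no zeros in $(0,x_0]$.

*Step 1: a bound in a half-plane.* Put
$$U(x)=\int\rho(x')\log|\operatorname{sh}(x-x'+i\pi)\operatorname{sh}(x-x'-i\pi)|\,dx'.$$
The function $\log(1+|\operatorname{sh}x|)$ is uniformly Lipschitz. It differs from $\log|\operatorname{sh}x|$ by at most $\log(1+1/|\operatorname{Re}x|)$. Hence $U=\log(1+|\operatorname{sh}|)+O(1)$ on $\mathbb C$.

Obtain $\rho_*$ from $\rho$ by moving its mass on $|x|>x_0-1$ uniformly onto $x_0-2\le|x|\le x_0-1$. Define $U_*$ from $\rho_*$ as above. On each half-line, $n(\rho-\rho_*)$ has integral zero and is $O(e^{-||x|-x_0|})$. The same two facts therefore give $n(U-U_*)=O(1)$ on $\mathbb C$.

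Poisson's formula in a strip of width $\pi$ reads $f=\rho*(f^++f^-)$. On $\mathbb R$ it gives
$$U+U^{++}=\log|\operatorname{sh}(x+\tfrac{i\pi}2)\operatorname{sh}(x+\tfrac{3i\pi}2)|,\qquad\log|F|=(2n+1)U+\log\operatorname{ch}+O(1).$$
By Lemma 8, $|T|\asymp|\tanh x|\operatorname{ch}x\,e^{(2n+1)U}$ on $[-x_0,x_0]$. Dividing (2) by this estimate, we obtain
$$|T/\operatorname{ch}|\le C\coth^2(\operatorname{Re}x)\,e^{(2n+1)U}$$
on the two segments $\operatorname{Im}x=\pm\pi$, $|\operatorname{Re}x|\le x_0-1$. Thus
$$\log\big|T(\operatorname{sh}^{++}\operatorname{sh}^{--})^2/\operatorname{ch}\big|-(2n+5)U_*$$
is at most $C$ on these segments. It is subharmonic on the rest of the cylinder $\mathbb C/(i\pi/\varepsilon)\mathbb Z$ and bounded above at both ends. So it is at most $C$ everywhere.

Consequently there is a holomorphic function $f$ on $\operatorname{Re}x>x_0-1$ with
$$|f|=|T/\operatorname{ch}|\,e^{-(2n+1)U_*}\le C,\qquad|f(x_0)|\ge1/C,\qquad|f(+\infty)|=|2\cos((d+1)\gamma)|.$$
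It is a holomorphic function of $e^{-2\varepsilon(x-x_0+1)}$ in the unit disc. Jensen's inequality in the disc gives $\mathfrak h\le C/\varepsilon$. In the half-plane it gives
$$\#\{\text{zeros of }f\text{ in }[x_0,x_0+R]\}\le C(1+R).\tag{12}$$

*Step 2: small $\varepsilon$.* Suppose that $\mathfrak h\to\infty$ along a subsequence. Then $\varepsilon\to0$ and $|f(+\infty)|\to2$. Let $x_0+R$ be the largest real point where $|f|=1$. By (12), $R\to\infty$. By the Schwarz lemma in the disc, $\varepsilon R\le C$.

Pass to a subsequence along which $f(x_0+R\xi)$ converges locally uniformly on $\operatorname{Re}\xi>0$ to a function $f_\infty$. Then $|f_\infty(1)|=1$. For each $\theta>0$, Hurwitz's theorem bounds the number of zeros with $\xi\in[\theta,1]$. Together with (12), this gives $\mathfrak h=o(R)$.

On $0<\operatorname{Im}x<\pi/\varepsilon$, put
$$Q_0(x)=\exp\Big((2n+1)\int\rho(x')\log\operatorname{sh}(x-x')\,dx'\Big),\qquad Q_1=Q/Q_0.$$
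Poisson's formula gives $Q_0^+Q_0^-=\operatorname{sh}^{2n+1}$. So (4) becomes
$$\frac T{Q_0^{++}Q_0^{--}}=\operatorname{ch}^+\frac{Q_1^{--}}{Q_1}+\operatorname{ch}^-\frac{Q_1^{++}}{Q_1}.$$
We also have
$$\frac{Q_1'}{Q_1}(x)=\sum_{\lambda\text{ non-real}}\frac{\operatorname{ch}}{\operatorname{sh}}(x-\lambda)-\int\frac{\operatorname{ch}}{\operatorname{sh}}(x-x')\,dm(x').$$

Let $x=x_0+R\xi$, with $\xi$ in a fixed closed disc in the open first quadrant. Choose the disc close enough to the real axis that $\operatorname{Im}x<\pi/4\varepsilon$. Each term of the sum has mean absolute value $O(1/R)$ over the disc. After integration by parts, the integral is $O(\mathfrak h/R)$. So $Q_1'/Q_1\to0$ in mean.

Integrating along vertical segments shows that $Q_1^{\pm\pm}/Q_1\to1$ in measure. On the disc we also have $\operatorname{ch}^\pm/\operatorname{ch}\to1$ and $n(U-U_*)=O(1/R)$. Since $|Q_0^{++}Q_0^{--}|=e^{(2n+1)U}$, it follows that $|f_\infty|=2$ on the disc. So $f_\infty$ is constant, which contradicts $|f_\infty(1)|=1$. ∎

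## 6. The sum rule

Call the non-real roots and the atoms of $\nu$ *sources*. By Lemma 9 their number is bounded, and so are $\|\nu\|$ and $\|m\|_\infty$.

Pass to a subsequence along which $\varepsilon$ converges, the number of non-real roots is constant, and each $|\operatorname{Im}\lambda|$ is bounded or tends to infinity. Roots of the last kind are *remote*. They occur only if $\varepsilon\to0$.

A *cut* is a sequence $y=\log n-D$, with $D\to\infty$ and $D=o(\log n)$, such that no source has real part in $[y-9D,\,y+9D/10]$. Fix a cut, and use the following notation.

- $\nu_o$ is the restriction of $\nu$ to $(y,\infty)$.
- $\mathcal O$ is the set of non-real, non-remote roots with $\operatorname{Re}\lambda>y$.
- $J=|\mathcal O|$, and $B_o$ is the contribution of $\mathcal O$ to $B$.

Put
$$\kappa=s_\infty-\nu_o(\mathbb R)+\sum_{\lambda\in\mathcal O}\omega_\lambda.$$
Then $\kappa+\delta g$ is a bounded integer. It equals $r(y)$ if there are no remote roots.

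Write $\equiv$ for equality modulo $\frac12\mathbb Z$ up to $o(1)$.

**Lemma 10.** For every cut, $\mathcal E\equiv\dfrac{\kappa^2}{4g}-\dfrac1{24}$.

*Proof.* Let $I=[y-8D,\,y+4D/5]$. By (10), $w$ extends to a bounded holomorphic function within distance $1$ of $I$. On $I$ we therefore have $z=-Z'-w'\asymp Z\asymp e^{D+y-x}$ and $z',z''=O(Z)$.

Let $\phi$ be a bounded $1$-periodic function of mean zero, and let $f\in C^2_c(I)$. Two integrations by parts give
$$\Big|\int\phi(W)f\,dx\Big|\le C\int\big(|f|+|f'|+|f''|\big)Z^{-2}dx.\tag{13}$$
This applies to $\phi(W)=s$ and to $\phi(W)=s^2-\frac1{12}$.

Let $\chi$ be the translate by $y$ of a fixed smooth step function, with $\chi=0$ to the left of $y-1$ and $\chi=1$ to the right of $y+1$.

*Step 1: the energy in terms of the sources.* We claim that
$$\mathcal E=\int Z\,d\nu_o+\int\chi s\,dZ-\sum_{\lambda\in\mathcal O\text{ close}}Z(\lambda)+o(1).\tag{14}$$
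Take the logarithmic derivative of $t\tanh(x/2)=G(1+a)$ at $x_*=y+i\pi/4$. Put $\mu=2\pi e^{x_*}/(2n+1)$, so that $|\mu|\asymp e^{-D}$.

By Lemma 8 and Cauchy's estimate, the left side gives $-\mu\mathcal E+o(e^{-D})$. Near $x_*$ we have $|a|=e^{2\pi\operatorname{Im}(Z+w)}\le C\exp(-e^D/C)$, so the factor $1+a$ is negligible. With $\mathcal K(x)=1/\sinh(x_*-x)$, formula (5) reads
$$\frac{G'}G(x_*)=\int\mathcal K\,d\nu+\int s\,d\mathcal K-\sum_{\lambda\text{ close}}\mathcal K(\lambda).$$

To the left of $y-1$ we have $\mathcal K=O(e^{\operatorname{Re}x-y})$. To the right of $y+1$ we have $\mathcal K=-\mu Z+O(e^{-3(\operatorname{Re}x-y)})$. So the sources contribute $-\mu$ times their terms in (14), up to $O(e^{-2D})$.

On $\mathbb R$, the function $\mathcal K'+\mu\chi Z'$ and its first two derivatives are $O(\min(e^{x-y},e^{-3(x-y)}))$. Its integral against $s$ is $O(e^{-2D})$, by (13) inside $I$ and by direct estimation outside. This proves (14).

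*Step 2: removing the other sources.* Put $\varphi=\chi s+\widetilde\nu_o+\sigma-s_\infty$. Let $m_o,w_o$ be the bounded solution of
$$m_o=w_o-\varphi,\qquad w_o=\sigma-k*m_o-\widetilde B_o.\tag{15}$$
Subtracting (15) from (10) gives
$$w-w_o=\psi*\big((1-\chi)s+\widetilde\nu-\widetilde\nu_o\big)-(1-\psi*)\big(\widetilde B-\widetilde B_o-\widetilde b\big).$$
This function vanishes at $+\infty$. Its total variation on $[y-1,\infty)$ is $o(1)$, for two reasons.

- By (11) and (13), the term containing $s$ contributes $O(e^{-2D}+1/D)$.
- The measures $\nu-\nu_o$ and $B-B_o-b$ have bounded total variation, and variation $o(1)$ on $[y-8D,\infty)$. For remote roots this uses $|k(x-\lambda)|\le C|x-\lambda|^{-2}$. By (11), they contribute $o(1)$.

It follows that $m-m_o$ is bounded, and is $o(1)$ on $[y+1,\infty)$. Since $B_o$ has $L^1$ norm $o(1)$ outside that half-line, $\int B_o(m-m_o)=o(1)$.

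*Step 3: three congruences.* Since $W\in\frac12+\mathbb Z$ on the support of $\nu$,
$$\int Z\,d\nu_o\equiv-\int w_o\,d\nu_o.\tag{16}$$
Since $s\,dW=d(s^2/2)$, integration by parts and (13) give
$$\int\chi s\,dZ\equiv\frac{s_\infty^2}2-\frac1{24}-\int\chi s\,dw_o.\tag{17}$$

The third congruence comes from $\prod_{\lambda\in\mathcal O}a(\lambda)=\pm1$. With $S=e^{-2i\gamma}\operatorname{sh}^{++}/\operatorname{sh}^{--}$, write
$$a(x)=e^{-2\pi i\sigma}\,\frac{e^{i\gamma}\operatorname{ch}^-}{\operatorname{ch}^+}\Big(\frac{e^{i\gamma}\operatorname{sh}^-}{\operatorname{sh}^+}\Big)^{2n+1}\prod_{Q(\lambda')=0}S(x-\lambda').$$
The factors contribute to the product as follows.

- The factor containing $\operatorname{ch}$ gives $1+o(1)$. So do the non-real roots outside $\mathcal O$, because $S(x)-1=O(1/\operatorname{Re}x)$ for $\operatorname{Re}x>1$, and $S(x)-1=O(\varepsilon+1/|x|)$ for large $|x|$ on the cylinder.
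- Since $S(x)S(-x)=e^{-4i\gamma}$, the roots in $\mathcal O$ give $\pm e^{-2\pi i\varepsilon J^2}$.
- The real roots give $\exp\big(2\pi i\int B_o\widetilde M\big)$, where $\widetilde M=Z+m$.
- The power of $\operatorname{sh}^-/\operatorname{sh}^+$ gives $\exp\big(-2\pi i(2n+1)\sum_{\lambda\in\mathcal O}\int_\lambda^\infty k_{\pi/2}\big)$, with horizontal paths of integration.

For $\operatorname{Re}x>0$, the function $k_{\pi/2}(x)-\int k(x-x')\rho(x')\,dx'$ equals $\rho(x)$ when $|\operatorname{Im}x|<\pi$, by analytic continuation. It vanishes when $\pi<|\operatorname{Im}x|\le\pi/2\varepsilon$, by Poisson's formula for $\operatorname{ch}/\operatorname{sh}$. Taking logarithms of the product therefore gives
$$-\sum_{\lambda\in\mathcal O\text{ close}}Z(\lambda)\equiv\sigma J+\varepsilon J^2-\int B_om_o.\tag{18}$$

*Step 4: summation.* At $+\infty$ we have $w_o=\varphi=\sigma$ and $m_o=0$. Let $m_-$ and $\varphi_-$ be the limits of $m_o$ and $\varphi$ at $-\infty$. Integration by parts, using $\varphi=w_o-m_o$, gives
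$$\frac{s_\infty^2}2-\int w_o\,d\nu_o-\int\chi s\,dw_o=\frac{(\sigma-s_\infty)^2-\varphi_-^2}2+\frac{m_-^2}2+\int m_o\,dw_o.$$
The first fraction on the right lies in $\frac12\mathbb Z$, because $\sigma-s_\infty$ and $\varphi_-$ are integers. By (15) and the identity $\widetilde k(x)+\widetilde k(-x)=2g-1$,
$$\int m_o\,dw_o-\int B_om_o=\iint\widetilde k(x-x')\,dm_o(x)\,dm_o(x')=\frac{2g-1}2\,m_-^2.$$
So (14) and (16)–(18) yield
$$\mathcal E\equiv gm_-^2+\sigma J+\varepsilon J^2-\tfrac1{24}.$$
At $-\infty$, (15) gives $m_-=\kappa/2g-J$. Hence
$$\mathcal E\equiv\frac{\kappa^2}{4g}+(\sigma-\kappa)J+J^2-\frac1{24}.$$
Since $\sigma-\kappa$ is an integer, the lemma follows. ∎

## 7. Proofs of the main results

**Proof of Proposition 5.** Let $\Lambda$ be the limit of $\mathcal E-\Delta_d$. The function $\cosh2\varepsilon x$ is real on $\operatorname{Im}x=\pi/2\varepsilon$, and the solution space of (4) is two-dimensional. So we can choose a real solution $Q$ with a wide root at
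$$\log n-D_0+i\pi/2\varepsilon.$$
Varying $D_0$ in $[\sqrt{\log n},\sqrt{\log n}+1]$, we can make $Q$ generic.

Each source excludes only an interval of length $\log100$ of values of $\log D$ in the definition of a cut. So there are cuts $y_1>y_2$ with
$$(\log n)^{1/4}\le D_1\le D_0/10,\qquad10D_0\le D_2\le(\log n)^{3/4}.$$
Pass to a subsequence along which $g\to g_*$, $\delta$ is constant, and the two values of $\kappa+\delta g$ are constant integers $r_1,r_2$. Lemma 10 gives
$$\Lambda-\frac{r_i^2-1}{4g_*}\in\tfrac12\mathbb Z\qquad(i=1,2).$$
If $g_*$ is rational, then so is $\Lambda$.

If $g_*$ is irrational, then $r_1^2=r_2^2$, and there are no remote roots. The prescribed root lies between the two cuts, so (9) gives $r_1<r_2\le1$. Hence $r_2=1$ and $\Lambda\in\frac12\mathbb Z$. ∎

**Proof of Theorem 1.** First let $\gamma=\pi/2$, so that $v=2$ and $E_n^*=1-2n/\pi$. The spin chain is then a free-fermion system with one-particle energies $0$ and $-2\cos(\pi i/n)$, $1\le i<n$.

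Let $\Sigma_l$ be the multiset of sums of $l$ of the latter $n-1$ energies, taken with distinct indices. For $l=(n-d)/2$, the sector $S^z=d/2$ has spectrum $\Sigma_l\cup\Sigma_{l-1}$. By (F4), the spectrum on $V_{n,d}$ is $\Sigma_l$ with $\Sigma_{l-2}$ removed.

The minimum of $\Sigma_l$ is
$$1-\frac{\cos((d-1)\pi/2n)}{\sin(\pi/2n)}=E_n^*+\frac{2\pi}n\big(\Delta_d+o(1)\big).$$
The elements of $\Sigma_l$ are indexed by partitions, and adding a box increases the energy. A fixed partition of $N$ adds $(2\pi/n)(N+o(1))$ to the minimum. The same holds for $\Sigma_{l-2}$, with $\Delta_d$ replaced by $\Delta_d+d+1$. This proves the theorem at $\gamma=\pi/2$.

Now put
$$f_n(\gamma)=\frac{n(E_j-E_n^*)}{\pi v}-\Delta_d.$$
This function is continuous on $[0,\pi/2]$, and $f_n(\pi/2)\to N_j$. Suppose that $f_n$ does not converge uniformly to $N_j$. By the intermediate value theorem, some irrational number $\Lambda$ is a value $f_n(\gamma_n)$ for infinitely many $n$. Perturb $\gamma_n$ so that it lies in $(0,\pi/2)$, $\gamma_n/\pi$ is irrational, and $f_n(\gamma_n)\to\Lambda$. This contradicts Proposition 5. ∎

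**Proof of Theorem 2.** Section 3 did not use the irrationality of $\varepsilon$. Put $p=\sin(\pi u/\gamma)$. Since $\log|F|$ is affine in $n$, an eigenvalue of $\mathbf D(u)$ has modulus $e^{-nf_1-f_2}|t(p)|$. By Lemma 8 and Theorem 1, it suffices to show that $|t(p)|\ge e^{-C/n}$ forces $\mathcal E$ to be bounded.

Under that assumption, (6) gives
$$\sum_k\frac{\operatorname{Re}p_k}{1+|p_k|^2}+\int\frac{|\ell|\,d\xi}{1+\xi^2}=O(1/n).$$
For fixed $\gamma<\pi/2$, the first bound in (3) shows that $Y\to0$ uniformly near $x=0$. So in a fixed neighbourhood of $p=0$, $t$ has no zeros and $|\ell|\le|Y|$. Hence (7) holds, and $\mathcal E$ is bounded. ∎

**Proof of Corollary 3.** Let $s_0<s_1<\cdots$ be the sequence $s,\ 2p'-s,\ 2p'+s,\dots$. The module $V_{n,s_k-1}$ has composition factors $I_{n,s_k-1}$ and $I_{n,s_{k+1}-1}$ [14]. In the Grothendieck group,
$$[I_{n,s-1}]=\sum_{k<K}(-1)^k[V_{n,s_k-1}]+(-1)^K[I_{n,s_K-1}].$$
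By Theorem 1, the rescaled spectrum of the last module lies above $\Delta_{s_K-1}-o(1)$, and $\Delta_{s_K-1}\to\infty$ as $K\to\infty$. So the limiting spectrum has generating function
$$\frac{q^{-c/24}}{\prod_{k\ge1}(1-q^k)}\sum_{k\in\mathbb Z}\big(q^{h_{1,s+2kp'}}-q^{h_{1,-s+2kp'}}\big).$$
This is the Rocha-Caridi formula for the irreducible character. ∎

**Proof of Corollary 4.** At $\gamma=0$, the Heisenberg Hamiltonian is $H_n/2+(n-1)/4$, and $V_{n,2S}$ is the multiplicity space of spin $S$. Here $v=\pi$, $\Delta_{2S}=S^2-\frac1{24}$ and $E_n^*=\pi/2-(2n+1)\log2$. The energies follow from Theorem 1. The gap follows because the lowest energy at spin $S$ increases with $S$ [18]. ∎

## References

1. J. Belletête, Y. Saint-Aubin, *The principal indecomposable modules of the dilute Temperley–Lieb algebra*, J. Math. Phys. 55 (2014) 111706.
2. V. Pasquier, H. Saleur, Nucl. Phys. B 330 (1990) 523. See also H. Saleur, M. Bauer, Nucl. Phys. B 320 (1989) 591.
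3. F. Alcaraz, M. Barber, M. Batchelor, R. Baxter, G. Quispel, J. Phys. A 20 (1987) 6397.
4. P. Pearce, J. Rasmussen, J.-B. Zuber, *Logarithmic minimal models*, J. Stat. Mech. (2006) P11017.
5. P. Pearce, J. Rasmussen, J. Stat. Mech. (2007) P02015; A. Morin-Duchesne, J. Phys. A 44 (2011) 495003.
6. M. Shokrian Zini, Z. Wang, *Conformal field theories as scaling limit of anyonic chains*, arXiv:1706.08497.
7. A. Morin-Duchesne, A. Klümper, P. Pearce, *Conformal partition functions of critical percolation from $D_3$ thermodynamic Bethe ansatz equations*, arXiv:1701.08167.
8. A. Morin-Duchesne, J. Rasmussen, P. Ruelle, Y. Saint-Aubin, *On the reality of spectra of $U_q(sl_2)$-invariant XXZ Hamiltonians*, arXiv:1502.01859.
9. K. Kozlowski, *On condensation properties of Bethe roots associated with the XXZ chain*, arXiv:1508.05741.
10. H. Duminil-Copin, K. Kozlowski, P. Lammers, I. Manolescu, *Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$*, arXiv:2603.06268.
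11. OpenAI, *Conformal limits of critical square-lattice random-cluster interfaces*, preprint (2026).
12. E. Sklyanin, J. Phys. A 21 (1988) 2375; P. Kulish, E. Sklyanin, J. Phys. A 24 (1991) L435.
13. L. Mezincescu, R. Nepomechie, *Fusion procedure for open chains*, J. Phys. A 25 (1992) 2533; and Nucl. Phys. B 372 (1992) 597.
14. D. Ridout, Y. Saint-Aubin, Adv. Theor. Math. Phys. 18 (2014) 957.
15. J.-M. Maillet, G. Niccoli, *On quantum separation of variables*, J. Math. Phys. 59 (2018) 091417.
16. G. Pronko, Yu. Stroganov, J. Phys. A 32 (1999) 2333.
17. A. Klümper, M. Batchelor, P. Pearce, J. Phys. A 24 (1991) 3111; C. Destri, H. de Vega, Nucl. Phys. B 504 (1997) 621.
18. E. Lieb, D. Mattis, J. Math. Phys. 3 (1962) 749.
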